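\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Cantor Spectrum at Every Frequency]{Cantor Spectrum for Multidimensional Quasi-Periodic Schr\"odinger Operators with Continuous Potentials at Every Frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Schr\"odinger operators on $\Z^d$ with potentials $f(\theta+n\cdot\alpha)$, where $f$ is a continuous function on the circle. For every $d$ and every rationally independent $\alpha$, we prove that there are arbitrarily small $f$ for which all gaps allowed by gap labelling are open. In particular, the spectrum is a Cantor set. We also prove that every continuous function lies within a distance depending only on $d$ of such an $f$.
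\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/\Z$, and let $\alpha\in\R^d$ be such that $1,\alpha_1,\dots,\alpha_d$ are rationally independent. A continuous function $f:\T\to\R$ and a phase $\theta\in\T$ define the potential $f(\theta+n\cdot\alpha)$ on $\Z^d$. We ask whether the associated Schr\"odinger operator can have Cantor spectrum when $d\ge2$ and $\alpha$ is prescribed.

For $d=1$, Avila, Bochi and Damanik show that a generic continuous $f$ gives Cantor spectrum \cite{ABD1}, with all gaps open \cite{ABD2}. They perturb $SL(2,\R)$-cocycles, which are not available for $d\ge2$. In higher dimensions, moreover, weak potentials tend to produce few gaps. A small periodic potential on $\Z^d$ opens at most one \cite{HJ}.

Three earlier works give Cantor spectrum for $d\ge2$. Damanik, Fillman and Gorodetski \cite{DFG} construct limit-periodic examples. Helffer, Liu, Qu and Zhou \cite{HLQZ} construct quasi-periodic examples for a dense set of frequencies. In both cases the potential is separable, that is, a sum of functions of one coordinate each. The work closest to ours is that of Kachkovskiy, Parnovski and Shterenberg \cite{KPS}, who prove that all gaps are open for generic sawtooth-type $f$. They assume that $\alpha$ is Diophantine and that the coupling is large, and their gaps are created by the discontinuity of $f$.

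In this paper, we obtain all gaps open with continuous $f$, for every $\alpha$, and at arbitrarily weak coupling. The main difficulty is continuity. Gaps are comparatively easy to open with step functions, but when a jump is interpolated, eigenvalues sweep through the gap. We show that the total spectral flow vanishes if all jumps lie on one orbit. We then use a no-crossing rule for diagonal perturbations to find an interpolation along which no eigenvalue meets a chosen energy.

Several ingredients adapt known ideas. The no-crossing rule is a version of the one of von Neumann and Wigner \cite{vNW}. Interpolation of the jumps of Sturmian potentials on $\Z$ appears in Kellendonk and Prodan \cite{KP}. Our induction on scales is a simple form of multiscale analysis \cite{FS}, and randomizing a sampling function scale by scale is an idea of Chulaevsky \cite{Ch}. The use of separable potentials at weak coupling comes from \cite{DFG}.

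\section{Statement of results}

Throughout, $d\ge1$ and $\alpha$ are fixed as above. For a bounded real potential $V$ on $\Z^d$, let $H_V=\Delta+V$, where $\Delta$ is the adjacency operator of $\Z^d$. Norms of functions and potentials are supremum norms. We write $|n|=\max_i|n_i|$ and $Q_L(x)=\{y:|y-x|\le L\}$. A superscript $Q$ denotes the restriction of an operator to $\ell^2(Q)$.

For a bounded measurable $g:\T\to\R$, set $V_{g,\theta}(n)=g(\theta+n\cdot\alpha)$ and $H_{g,\theta}=H_{V_{g,\theta}}$. Define
$$\Sigma_g=\overline{\bigcup_\theta\sigma(H_{g,\theta})},\qquad
N_g(E)=\int_\T\langle\delta_0,\one_{(-\infty,E]}(H_{g,\theta})\delta_0\rangle\,d\theta .$$

\subsection{Continuous sampling functions}

If $f\in C^0(\T,\R)$, then $\sigma(H_{f,\theta})=\Sigma_f$ for all $\theta$. The value of $N_f$ on a gap, called its label, belongs to
$$\cM=\Z+\Z\alpha_1+\dots+\Z\alpha_d .$$

\begin{defn}
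We let $\cO$ be the set of $f\in C^0(\T,\R)$ with \emph{all gaps open}: for every $\ell\in\cM\cap(0,1)$ there is $E\notin\Sigma_f$ with $N_f(E)=\ell$.
\end{defn}

The function $N_f$ is continuous, $\Sigma_f$ is its set of points of increase, and $\cM$ is dense. Hence $\Sigma_f$ is a Cantor set for every $f\in\cO$.

\begin{thm}\label{weak}
For every $\epsilon>0$ there is $f\in\cO$ with $\|f\|<\epsilon$.
\end{thm}

Our second result concerns the distance from an arbitrary function to $\cO$.

\begin{defn}
Let $\lambda>0$, and let $\omega(n)$, $n\in\Z^d$, be independent and uniform on $[-\lambda,\lambda]$. We call $f$ \emph{$\lambda$-localizing} if there are $s\in(0,1)$ and $C,\mu>0$ such that
$$\mathbb E\,\big|\big((H_{f,\theta}+\omega)^Q-E\big)^{-1}(x,y)\big|^s\le Ce^{-\mu|x-y|}$$
for all $\theta\in\T$, all $E\in\R$, all cubes $Q$ and all $x,y\in Q$.
\end{defn}

\begin{thm}\label{strong}
\begin{enumerate}[label=(\alph*)]
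\item There is $C_d$, depending only on $d$, such that $\dist(f,\cO)\le C_d$ for every $f\in C^0(\T,\R)$.
\item More precisely, $\dist(f,\cO)\le\lambda$ whenever $f$ is continuous and $\lambda$-localizing.
\item If a dense set of $f$ is $\lambda$-localizing for all $\lambda>0$, then $\cO$ is a dense $G_\delta$ subset of $C^0(\T,\R)$.
\end{enumerate}
\end{thm}

\subsection{Step functions}

By a \emph{step function} we mean a right-continuous, piecewise constant function on $\T$ with finitely many jumps, all lying on the orbit $\{n\cdot\alpha:n\in\Z^d\}$. The following theorem requires no assumption on the coupling.

\begin{thm}\label{smooth}
Let $g$ be a step function, let $E\notin\Sigma_g$, and let $f\in C^0(\T,\R)$. Then there are $f'\in C^0(\T,\R)$ and $E'\notin\Sigma_{f'}$ such that $\|f'-f\|\le10\|g-f\|$ and $N_{f'}(E')=N_g(E)$.
\end{thm}

\subsection{Discussion of the results}

For $d\ge2$ and nonconstant continuous $f$, the potential $V_{f,\theta}$ is never separable. Indeed, separability gives $\hat f(k)(e^{2\pi ik\alpha_1}-1)(e^{2\pi ik\alpha_2}-1)=0$ for all $k$. To our knowledge, Theorem \ref{weak} provides the first non-separable continuous quasi-periodic operators on $\Z^d$ with Cantor spectrum. It shows that there is no frequency at which small continuous potentials obey a Bethe--Sommerfeld property.

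Theorem \ref{strong}(a) says that every profile can be approximated at large coupling. If $\kappa>C_d/\epsilon$, then every continuous $f$ is within $\epsilon$ of some $f'$ with $\kappa f'\in\cO$.

We do not prove that $\cO$ is dense for $d\ge2$, so the full analogue of \cite{ABD1,ABD2} remains open. Theorem \ref{strong}(c) reduces it to a statement on random operators, which is expected for $d=2$ and not for $d\ge3$. The recent preprint \cite{OAI} asserts pure point spectrum at every disorder for $d=2$ and $f=0$, which is weaker than what we would need. We also obtain no modulus of continuity for our functions.

\section{Results for ergodic and random operators}

We collect here the known results that will be used.

\begin{lem}[see \cite{AW}, Chapter 3, and \cite{Be,El} for (d)]\label{ids}
Let $g,h$ be bounded and measurable.
\begin{enumerate}[label=(\alph*)]
\item $N_g$ is continuous. If $g$ is continuous, $\Sigma_g$ is the support of $dN_g$.
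\item If $g\le h$, then $N_h\le N_g$.
\item $|N_g(E)-N_h(E)|\le\operatorname{Leb}\{g\ne h\}$.
\item If $g$ is continuous and $E\notin\Sigma_g$, then $N_g(E)\in\cM$.
\end{enumerate}
\end{lem}

By (b), gaps are stable together with their labels. If $\dist(E,\Sigma_g)>\|g-h\|$, then
\begin{equation}\label{stable}
\dist(E,\Sigma_h)\ge\dist(E,\Sigma_g)-\|g-h\|,\qquad N_h(E)=N_g(E).
\end{equation}

\begin{lem}[Krein; see \cite{BY}]\label{krein}
Let $V'-V$ have finite support, and let
$$D(z)=\det\big(1+(V'-V)(H_V-z)^{-1}\big),\qquad\operatorname{Im}z>0,$$
with $\arg D(z)\to0$ as $z\to i\infty$. Then $\xi(e;V,V')=\pi^{-1}\arg D(e+i0)$ exists for almost every $e$, is bounded and compactly supported, and
$$\Tr\big(P(H_{V'})-P(H_V)\big)=\int P'(e)\,\xi(e;V,V')\,de$$
for every polynomial $P$. Outside $\sigma(H_V)\cup\sigma(H_{V'})$, the function $\xi$ is integer valued and locally constant.
\end{lem}

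\begin{lem}\label{random}
Let $\omega(n)$ be independent and uniform on an interval of length $w$.
\begin{enumerate}[label=(\alph*)]
\item \textup{(Wegner \cite{We})} For any $V$, any finite $Q$, and an absolute constant $C$,
$$\mathbb P\{\dist(E,\sigma(H^Q_{V+\omega}))\le\eta\}\le C|Q|\eta/w .$$
\item \textup{(Aizenman--Molchanov \cite{AM}; see \cite{AW}, Chapter 6)} There is $C_d$ such that every bounded $f$ is $C_d$-localizing.
\item \textup{(Kunz--Souillard \cite{KS}; see \cite{AW}, Chapter 12)} Let $d=1$. There are $C,\mu>0$ such that for every finite interval $I$ and all $x,y\in I$, the normalized eigenvectors $\psi_j$ of $H_\omega^I$ satisfy
$$\mathbb E\sum_j|\psi_j(x)\psi_j(y)|\le Ce^{-\mu|x-y|}.$$
\end{enumerate}
\end{lem}

We use the Lov\'asz local lemma \cite{EL} in the following form (see \cite{AS}). Consider finitely many events, each determined by some of a family of independent variables. Suppose each event shares variables with at most $D$ events, itself included, and has probability at most $1/(eD)$. Then with positive probability none of them occurs.

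Finally, the energies at which $H_Vu=Eu$ has a nonzero polynomially bounded solution are dense in $\sigma(H_V)$ (see \cite{AW}, Chapter 7). Semialgebraic maps do not increase dimension, and injective ones preserve it \cite{BCR}. A closed semialgebraic set of codimension at least two does not disconnect a convex open set.

\section{Proof of results}

\subsection{Proof for step functions}

For a step function $g$, put
$$V^+(n)=g(n\cdot\alpha),\qquad V^-(n)=g(n\cdot\alpha-0),\qquad J(g)=\{n:V^+(n)\ne V^-(n)\}.$$
The set $J(g)$ is finite. Since $V^-$ is a pointwise limit of potentials $V_{g,\theta}$, the spectra of both $H_{V^+}$ and $H_{V^-}$ lie in $\Sigma_g$.

\begin{lem}\label{flow}
If $E\notin\Sigma_g$, then $\xi(E;V^-,V^+)=0$.
\end{lem}

\begin{proof}
Let $P$ be a polynomial. The function $\theta\mapsto\langle\delta_0,P(H_{g,\theta})\delta_0\rangle$ is a step function. Its jump at $n\cdot\alpha$ is $\langle\delta_n,(P(H_{V^+})-P(H_{V^-}))\delta_n\rangle$. The points $n\cdot\alpha$ are distinct, and the jumps of a step function on the circle add up to zero. Thus $\Tr(P(H_{V^+})-P(H_{V^-}))=0$. By Lemma \ref{krein}, $\xi=0$ almost everywhere, and hence near $E$.
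\end{proof}

Next is the no-crossing rule. We identify vectors with diagonal matrices.

\begin{lem}\label{nocross}
Let $A$ be an irreducible real symmetric $N\times N$ matrix. The set of $Z\in\R^N$ for which $A+Z$ has a multiple eigenvalue has dimension at most $N-2$.
\end{lem}

\begin{proof}
Subtracting the eigenvalue, we see that it suffices to prove that
$$\mathcal Z=\{Z:\dim\ker(A+Z)\ge2\}$$
has dimension at most $N-3$. If $Z\in\mathcal Z$, the kernel contains a vector $\phi$ with $\phi(x)\ne0$ for some $x$, and a vector $\psi\ne0$ with $\psi(x)=0$. Fix $x$ and the support $S$ of $\psi$. This splits $\mathcal Z$ into finitely many semialgebraic pieces.

By irreducibility there is $z\notin S$ such that $(A_{zy})_{y\in S}\ne0$. The equation at $z$ reads $\sum_{y\in S}A_{zy}\psi(y)=0$, so $\psi$ lies in a fixed hyperplane of $\R^S$. On $S$ we have $Z=-(A\psi)/\psi$, which depends only on the line through $\psi$. Hence $Z|_S$ ranges over a set of dimension at most $|S|-2$.

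Now let $Z,Z'$ lie in the same piece and agree away from $x$, with corresponding vectors $\phi,\phi'$. By symmetry of $A$,
$$(Z(x)-Z'(x))\,\phi(x)\phi'(x)=0,$$
so $Z=Z'$. Thus forgetting the coordinate $x$ is injective on the piece. Its dimension is at most $(|S|-2)+(N-1-|S|)=N-3$.
\end{proof}

\begin{lem}\label{path}
Let $V'-V$ have finite support, and let $\|V'-V\|\le r$ with $r>0$. Suppose $E\notin\sigma(H_V)\cup\sigma(H_{V'})$ and $\xi(E;V,V')=0$. Then there are $E'$ arbitrarily close to $E$, a finite set $\Lambda$, and a continuous path $Z_\tau$, $\tau\in[0,1]$, from $V$ to $V'$, such that for all $\tau$,
$$Z_\tau=V\text{ off }\Lambda,\qquad\|Z_\tau-V\|\le4r,\qquad E'\notin\sigma(H_{Z_\tau}).$$
\end{lem}

\begin{proof}
Let $Q$ be a cube containing the support of $V'-V$. Let $\Lambda$ consist of $Q$ and its nearest neighbors. The spectrum of $H_V^{\Lambda^c}$ is discrete near $E$, because $H_V-H_V^\Lambda\oplus H_V^{\Lambda^c}$ has finite rank. Choose $E'$ outside it, and so close to $E$ that the hypotheses hold at $E'$. With $B=\one_\Lambda\Delta\one_{\Lambda^c}$, let
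$$A(z)=\Delta^\Lambda-z-B(H_V^{\Lambda^c}-z)^{-1}B^*,\qquad A=A(E').$$
If $Z=V$ off $\Lambda$, the Schur complement formula shows that $H_Z-E'$ is invertible exactly when $A+Z|_\Lambda$ is. The rows of $B$ indexed by $Q$ vanish. So the rows of $A$ indexed by $Q$ are those of $\Delta-E'$, and $A$ is irreducible. From now on we restrict all potentials to $\Lambda$.

The determinant in Lemma \ref{krein} is $\det(A(z)+V')/\det(A(z)+V)$. For $\operatorname{Im}z>0$ both matrices have negative definite imaginary part, so their eigenvalues have arguments in $(-\pi,0)$. These arguments tend to $-\pi/2$ as $z\to i\infty$. As $z\to E'$, they tend to $-\pi$ for the negative eigenvalues and to $0$ for the positive ones. Since $\xi(E')=0$, the matrices $A+V$ and $A+V'$ have the same number $k$ of negative eigenvalues.

If $k=0$ or $k=|\Lambda|$, we take the segment from $V$ to $V'$. Otherwise let $\lambda_1(Y)\le\lambda_2(Y)\le\cdots$ be the eigenvalues of $A+Y$. By Lemma \ref{nocross}, there is a path $Y_\tau$ from $V$ to $V'$ in $\{\|Y-V\|<2r\}$ along which $\lambda_k<\lambda_{k+1}$. On this path $\lambda_k<2r$ and $\lambda_{k+1}>-2r$. Therefore the open intervals
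$$\big(\lambda_k(Y_\tau),\lambda_{k+1}(Y_\tau)\big)\cap(-2r,2r)$$
are nonempty. Their endpoints are continuous in $\tau$, and they contain $0$ for $\tau=0,1$. Choose $e(\tau)$ continuously in these intervals with $e(0)=e(1)=0$. Then $Z_\tau=Y_\tau-e(\tau)\one_\Lambda$ is the required path.
\end{proof}

We now insert such a path into the jumps of $g$. Let $Z_\tau$ be a continuous path from $V^-$ to $V^+$, with $Z_\tau=V^+$ off a finite set $F$. For small $\eta>0$, define
\begin{equation}\label{glue}
g^\eta(n\cdot\alpha+\tau\eta)=Z_\tau(n)\qquad(n\in F,\ \tau\in[0,1]),
\end{equation}
and let $g^\eta=g$ elsewhere. The function $g^\eta$ is continuous. For continuous $f$,
\begin{equation}\label{gluenorm}
\limsup_{\eta\to0}\|g^\eta-f\|\le\max\Big\{\|g-f\|,\ \sup_\tau\|Z_\tau-V_{f,0}\|\Big\}.
\end{equation}

\begin{lem}\label{gluing}
\begin{enumerate}[label=(\alph*)]
\item Given $R$, the following holds for all small $\eta$ and all $\theta$. On each cube of radius $R$, the potential $V_{g^\eta,\theta}$ agrees with $V_{g,\theta}$ or with a translate of some $Z_\tau$.
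\item Suppose $E$ is at distance at least $2\delta>0$ from $\Sigma_g$ and from every $\sigma(H_{Z_\tau})$. Then for all small $\eta$,
$$\dist(E,\Sigma_{g^\eta})\ge\delta,\qquad N_{g^\eta}(E)=N_g(E).$$
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\eta$ be smaller than all distances between distinct points $m\cdot\alpha$ with $m\in F+Q_{2R}(0)$. If the two potentials differ on the cube, it contains a site $x$ with $\theta+x\cdot\alpha=n\cdot\alpha+\tau\eta$, where $n\in F$ and $\tau\in[0,1]$. For $y$ in the cube, put $m=n+y-x$. Then $V_{g^\eta,\theta}(y)=g^\eta(m\cdot\alpha+\tau\eta)$. This equals $Z_\tau(m)$ by \eqref{glue} if $m\in F$. If $m\notin F$, it equals $g(m\cdot\alpha)=Z_\tau(m)$ by the choice of $\eta$.

(b) Let $H=H_{g^\eta,\theta}$ and $\chi_y(x)=\max\{0,1-|x-y|/R\}$. By (a), for $u\in\ell^2(\Z^d)$,
$$2\delta\|\chi_yu\|_2\le\|(H-E)\chi_yu\|_2\le\|\chi_y(H-E)u\|_2+\|[\Delta,\chi_y]u\|_2 .$$
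Take the $\ell^2$-norm in $y$. The sum $\sum_y\chi_y(x)^2$ is independent of $x$ and at least $cR^d$, while $\sum_y\|[\Delta,\chi_y]u\|_2^2\le CR^{d-2}\|u\|_2^2$. We obtain
$$\|(H-E)u\|_2\ge(2\delta-C/R)\|u\|_2 .$$
Choosing $R$ large gives the gap for all small $\eta$. Since $\eta\mapsto g^\eta$ is norm continuous, $N_{g^\eta}(E)$ is independent of small $\eta$ by \eqref{stable}. By Lemma \ref{ids}(c), it tends to $N_g(E)$ as $\eta\to0$.
\end{proof}

\emph{Proof of Theorem \ref{smooth}:}
We may assume $r=\|g-f\|>0$. As $f$ is continuous, both $V^+$ and $V^-$ are within $r$ of $V_{f,0}$. Lemmas \ref{flow} and \ref{path} give a path from $V^-$ to $V^+$ which stays within $9r$ of $V_{f,0}$. It avoids an energy $E'$ in the same gap of $\Sigma_g$ as $E$. By compactness of the path, Lemma \ref{gluing}(b) applies at $E'$. By \eqref{gluenorm}, we may take $f'=g^\eta$ with $\eta$ small. \qed

\medskip

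The last lemma of this subsection allows us to prescribe a label.

\begin{lem}\label{label}
Let $g$ be a step function and $\rho>0$. Put $g_t=g-\rho\one_{[0,t)}$, and suppose $\dist(E,\Sigma_{g_t})\ge\delta>0$ for all $t\in[0,1]$. If $\ell\in\cM$ and $N_g(E)\le\ell\le N_{g-\rho}(E)$, then $N_{g_t}(E)=\ell$ for some $t\in\cM\cap[0,1]$.
\end{lem}

\begin{proof}
For $0\le t<1$, let $W_t=V_{g_t,t}$ and $W_t'=W_t-\rho\delta_0$. The potential $W_t'$ is the pointwise limit of $V_{g_{t+h},t}$ as $h\downarrow0$. So both $H_{W_t}$ and $H_{W_t'}$ have spectrum at distance at least $\delta$ from $E$. Write $\xi_t=\xi(\,\cdot\,;W_t,W_t')$.

Fix a polynomial $P$ of degree $m$, and let $\Phi(t)=\int P\,dN_{g_t}$. This is a Lipschitz function. When $t$ is replaced by $t+h$, the quantity $\langle\delta_0,P(H_{g_t,\theta})\delta_0\rangle$ changes only on the arcs $[t,t+h)-n\cdot\alpha$ with $|n|\le m$. For small $h>0$ these arcs are disjoint. By right-continuity, the change on the $n$-th arc is $\langle\delta_{-n},(P(H_{W_t'})-P(H_{W_t}))\delta_{-n}\rangle$. By Lemma \ref{krein}, the right derivative of $\Phi$ is therefore $\int P'\xi_t$. On the other hand,
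$$\Phi(t)-\Phi(0)=-\int P'(e)\big(N_{g_t}(e)-N_g(e)\big)\,de .$$
Since $P$ is arbitrary,
\begin{equation}\label{slope}
N_{g_t}(e)-N_g(e)=-\int_0^t\xi_\tau(e)\,d\tau
\end{equation}
for almost every $e$. Both sides are constant near $E$, so \eqref{slope} holds at $e=E$.

The determinant of the pair $W_t,W_t'$ is
$$D_t(z)=1-\rho\langle\delta_0,(H_{W_t}-z)^{-1}\delta_0\rangle,$$
which maps the upper half-plane into the lower one. Hence $-\xi_t(E)$ is $1$ if $D_t(E)<0$, and $0$ if $D_t(E)>0$. The inverse of $D_t(E)$ is $1+\rho\langle\delta_0,(H_{W_t'}-E)^{-1}\delta_0\rangle$, so $|D_t(E)|\ge(1+\rho/\delta)^{-1}$.

Each $W_t(n)$ is piecewise constant in $t$, with finitely many breakpoints, all in $\cM$. Approximating $(e-E)^{-1}$ by polynomials, we see that $D_t(E)$ is a uniform limit of functions of this kind. As it is bounded away from zero, its sign is itself such a function.

By \eqref{slope}, $t\mapsto N_{g_t}(E)$ is continuous and piecewise affine, with slopes $0$ or $1$ and breakpoints in $\cM$. Its initial value is in $\cM$ by Theorem \ref{smooth} and Lemma \ref{ids}(d). So its values at the breakpoints are in $\cM$. The value $\ell$ is attained at an endpoint, at a breakpoint, or on a piece of slope $1$. In each case the parameter lies in $\cM$.
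\end{proof}

\subsection{Opening all gaps}

We fix the constants
$$\gamma=d+4,\qquad a=10d\gamma^2,\qquad\rho_L=L^{-2a-d}.$$
In this subsection, $L$ is an integer larger than a constant depending only on $d$.

\begin{defn}
Given $V$, $E$ and $x$, let $G=(H_V^{Q_L(x)}-E)^{-1}$. Let $\beta=\sum|G(x,y)|$, the sum being over all edges $(y,y')$ with $y\in Q_L(x)$ and $y'\notin Q_L(x)$.

The site $x$ is \emph{$(L,E)$-regular} if $G$ exists, $\|G\|\le L^a$ and $\beta\le1/4$. Otherwise it is \emph{singular}. It is \emph{strongly regular} if $\|G\|\le L^a/2$ and $\beta\le1/8$.

A potential is \emph{$(L,k)$-good} if, for every $E$, each cube of radius $L^\gamma$ contains at most $k$ sites that are $(L,E)$-singular. We write \emph{$L$-good} for $(L,L^{d+1})$-good. A function $g$ has one of these properties if all $V_{g,\theta}$ do.
\end{defn}

\begin{lem}\label{perturb}
Suppose $|(V'-E')-(V-E)|\le10\rho_L$ on $Q_L(x)$.
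\begin{enumerate}[label=(\alph*)]
\item If $x$ is strongly regular for $V,E$, then it is regular for $V',E'$.
\item If $x$ is regular for $V,E$, and $H_{V'}u=E'u$ at all sites of $Q_L(x)$, then $|u(x)|\le\frac12\max_{Q_{L+1}(x)}|u|$.
\end{enumerate}
\end{lem}

\begin{proof}
The resolvent identity gives $\|G'-G\|\le20L^{2a}\rho_L=20L^{-d}$. There are $O(L^{d-1})$ boundary edges, so $\beta$ changes by at most $1/8$. This proves (a). For (b), use $u(x)=-\sum G'(x,y)u(y')$.
\end{proof}

\begin{lem}\label{scale}
Let $V$ be $L$-good, $\|V'-V\|\le\rho_L$ and $L'=L^\gamma$. If
$$\dist\big(E,\sigma(H_{V'}^{Q_{L'}(x)})\big)\ge L'^{-a},$$
then $x$ is $(L',E)$-regular for $V'$.
\end{lem}

\begin{proof}
Let $G$ be the resolvent on $Q_{L'}(x)$. Let $|y-x|=L'$ and $u=G(\cdot,y)$, so that $|u|\le L'^a$.

The cube contains at most $L^{d+1}$ sites that are $(L,E)$-singular for $V$, and $L'=L^{d+4}$. So there is an integer $r$ with $L^2<r\le L'/2$ such that none of them lies in the shell $r-L^2\le|z-x|\le r+L^2$. Applying Lemma \ref{perturb}(b) $L$ times gives $|u(z)|\le2^{-L}L'^a$ whenever $|z-x|\in\{r,r+1\}$.

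The function $(H_{V'}-E)(\one_{Q_r(x)}u)$ is supported on these two layers and is bounded by $2d\,2^{-L}L'^a$. Applying $G$ to it, we get $|G(x,y)|\le CL'^{2a+d}2^{-L}$. Hence $\beta\le1/4$.
\end{proof}

We will place almost all jumps on a sparse part of the orbit. Fix a set $\cJ=\{n_1,n_2,\dots\}\subset\Z^d$ such that $|n_{k+1}|\ge2|n_k|>0$ and $\{n_k\cdot\alpha\}$ is dense in $\T$. A cube of radius $R\ge2$ contains $O(\log R)$ points of $\cJ$.

The next lemma passes from random potentials to step functions, with no arithmetic condition on $\alpha$.

\begin{lem}\label{sample}
Let $\varphi$ be a step function, $Q=Q_R(0)$, and let $\nu$ be the uniform distribution on an interval $K$. For each $\theta$, let $B_\theta\subset K^Q$ be a Borel set. Suppose $B_\theta$ is determined by $V_{\varphi,\theta}|_Q$ and by the order of the fractional parts of $\theta+n\cdot\alpha$, $n\in Q$. If $\nu^{\otimes Q}(B_\theta)\le1/(20|Q|^3)$ for all $\theta$, then there is a step function $\omega:\T\to K$ with $J(\omega)\subset\cJ$ and $V_{\omega,\theta}|_Q\notin B_\theta$ for all $\theta$.
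\end{lem}

\begin{proof}
Let $X$ consist of $0$ and the jump points of $\varphi$. Choose $h>0$ smaller than all distances between points of $X$, and such that $2h<\dist(n\cdot\alpha,\Z)$ for $0<|n|\le2R$. Partition $\T$ into half-open arcs with lengths in $[h,2h]$ and endpoints in $\{n_k\cdot\alpha\}$. Let $\omega$ take independent values with law $\nu$ on these arcs.

Cut $\T$ at the translates of the endpoints and of $X$ by $-n\cdot\alpha$, $n\in Q$. On each resulting piece, $B_\theta$ is constant and $V_{\omega,\theta}|_Q$ is a fixed list of $|Q|$ distinct variables. So each piece defines one bad event, of probability at most $1/(20|Q|^3)$.

An arc of length at most $2h$ contains at most $6|Q|$ cut points. Hence each variable occurs in at most $7|Q|^2$ events, and each event shares variables with at most $7|Q|^3$ events. Since $7e<20$, the local lemma applies.
\end{proof}

\begin{lem}\label{step}
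Let $f$ be $L$-good, and either continuous or a step function. Let $E_0\in\R$ and $L'=L^\gamma$. Then there is a step function $g$ with $f\le g\le f+\rho_L$ and $J(g)\subset J(f)\cup\cJ$ such that, for all $t\in[0,1]$, the function $g_t=g-\rho_L\one_{[0,t)}$ is $(L',(4L'+1)^d)$-good and
$$\dist(E_0,\Sigma_{g_t})\ge10\rho_{L'}.$$
Here $J(f)=\emptyset$ if $f$ is continuous.
\end{lem}

\begin{proof}
Choose a step function $\varphi$ with $f\le\varphi\le f+\rho_L/2$ and $J(\varphi)\subset J(f)\cup\cJ$. We apply Lemma \ref{sample} with $K=[0,\rho_L/2]$ and $R=2L'^\gamma$, and we will take $g=\varphi+\omega$.

For fixed $\theta$ and varying $t$, the potential of $g_t$ on $Q$ takes at most $|Q|+1$ forms. They are determined by the order of the fractional parts. Let $B_\theta$ be the event that, for one of these forms, one of the following happens:
\begin{enumerate}[label=(\Roman*)]
\item two disjoint cubes of radius $L'$ in $Q$ have eigenvalues within $2L'^{-a}$ of each other;
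\item a cube of radius $L'$ in $Q$ has an eigenvalue within $L'^{-a}$ of $E_0$.
\end{enumerate}
By Lemma \ref{random}(a), conditioning on one of the two cubes in (I), this event has probability at most $C|Q|^5L'^{-a}/\rho_L$. We have $|Q|^8\le CL^{8d\gamma^2}$ and $L'^{-a}/\rho_L\le L^{-3a+d}$. So Lemma \ref{sample} applies.

Now $\|g_t-f\|\le\rho_L$, so we can use Lemma \ref{scale}. As (I) fails for all $\theta$, any two $(L',E)$-singular sites in a cube of radius $L'^\gamma$ are within $2L'$ of each other. This proves goodness.

As (II) fails, all sites are $(L',E_0)$-regular. If $|E-E_0|\le10\rho_{L'}$, iterating Lemma \ref{perturb}(b) shows that every polynomially bounded solution of $H_{g_t,\theta}u=Eu$ vanishes. This proves the gap.
\end{proof}

We also record a consequence of Lemma \ref{gluing}(a). Suppose $g$ is $(L,k)$-good, and each cube of radius $2L^\gamma$ contains at most $m$ points of the set $F$ in \eqref{glue}. A site whose cube of radius $L$ misses $F$ is singular for $Z_\tau$ only if it is singular for $V_{g,0}$. Thus, for small $\eta$,
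\begin{equation}\label{gluegood}
g^\eta\text{ is }\big(L,\ k+m(2L+1)^d\big)\text{-good}.
\end{equation}

In the following proposition, it is essential that $\delta$ does not depend on $L^*$.

\begin{prop}\label{one}
Let $f$ be continuous and $L$-good, and let $\ell\in\cM\cap(0,1)$. Then there are $E\in\R$ and $\delta>0$ with the following property. For arbitrarily large $L^*$, there is a continuous $L^*$-good function $f^*$ such that
$$\|f^*-f\|\le11\rho_L,\qquad\dist(E,\Sigma_{f^*})\ge\delta,\qquad N_{f^*}(E)=\ell .$$
\end{prop}

\begin{proof}
Choose $E_0$ with $N_f(E_0)=\ell$, and let $g$ be given by Lemma \ref{step}. Since $g-\rho_L\le f\le g$, we have $N_g(E_0)\le\ell\le N_{g-\rho_L}(E_0)$. Lemma \ref{label} gives $t\in\cM\cap[0,1]$ such that the step function $h_1=g_t$ satisfies $N_{h_1}(E_0)=\ell$. Put $L_j=L^{\gamma^j}$ and $r=\rho_{L_1}$. Then
$$\|h_1-f\|\le\rho_L,\qquad\dist(E_0,\Sigma_{h_1})\ge10r .$$

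Apply Lemma \ref{step} repeatedly, with $t=0$. We obtain step functions $h_j$ that are $(L_j,(4L_j+1)^d)$-good, with
$$\|h_{j+1}-h_j\|\le\rho_{L_j},\qquad J(h_j)\subset J(h_1)\cup\cJ .$$
In particular $\|h_j-h_1\|\le2r\le\rho_L$. Let $V_j^\pm$ be the two potentials associated with $h_j$. Let $V_\infty^-$ be the uniform limit of $V_j^-$, and let $Y=V_\infty^--V_1^-$, so that $\|Y\|\le2r$.

For $s\in[0,1]$, the energy $E_0$ is outside the spectra of both potentials $V_1^\pm+sY$. Their determinant is jointly continuous and nonzero for $s\in[0,1]$ and $z\in E_0+i[0,\infty)$. So $\xi(E_0;V_1^-+sY,V_1^++sY)$ is independent of $s$, and it vanishes by Lemma \ref{flow}.

Since $\|V_1^+-V_1^-\|\le2\rho_L$, Lemma \ref{path} gives a path from $V_\infty^-$ to $V_1^++Y$. It stays within $8\rho_L$ of $V_\infty^-$ and is constant off a finite set $\Lambda\supset J(h_1)$. There are $E$ with $|E-E_0|\le r$ and $\delta\in(0,r)$ such that all spectra along the path are at distance at least $4\delta$ from $E$.

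Let $j$ be so large that $\|V_j^--V_\infty^-\|\le2\delta$. Add $V_j^--V_\infty^-$ to the path. The new path starts at $V_j^-$, ends at $V_1^++V_j^--V_1^-$, and keeps a distance $2\delta$ from $E$. Continue it by the segment to $V_j^+$. This segment lies within $2r$ of $V_1^+$, so its spectra are at distance at least $7r$ from $E$.

We now have a path from $V_j^-$ to $V_j^+$. It stays within $10\rho_L$ of $V_{f,0}$ and is constant off $F=\Lambda\cup J(h_j)\subset\Lambda\cup\cJ$. By \eqref{stable}, $\dist(E,\Sigma_{h_j})\ge7r$ and $N_{h_j}(E)=\ell$.

Take $L^*=L_j$ and $f^*=h_j^\eta$ with $\eta$ small. The three stated properties follow from \eqref{gluenorm} and Lemma \ref{gluing}(b). Finally, \eqref{gluegood} applies with $m=|\Lambda|+O(\log L_j)$. Since $\Lambda$ does not depend on $j$, the function $f^*$ is $L_j$-good for large $j$.
\end{proof}

\begin{prop}\label{all}
If $f$ is continuous and $L$-good, then $\dist(f,\cO)\le22\rho_L$.
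\end{prop}

\begin{proof}
Enumerate $\cM\cap(0,1)$ as $\ell_1,\ell_2,\dots$. Start from $f_0=f$ and $K_0=L$. Given a continuous $K_{k-1}$-good function $f_{k-1}$, apply Proposition \ref{one} with the label $\ell_k$. We obtain $E_k$, $\delta_k$ and a continuous $K_k$-good function $f_k$, where we choose the scale $K_k$ so that
$$\rho_{K_k}\le\min\{\rho_{K_{k-1}}/2,\ \delta_k/44\}.$$
The functions $f_k$ converge uniformly to some $f_\infty$, and $\|f_\infty-f_k\|\le22\rho_{K_k}$ for all $k\ge0$. For $k\ge1$ this is at most $\delta_k/2$. By \eqref{stable}, $E_k\notin\Sigma_{f_\infty}$ and $N_{f_\infty}(E_k)=\ell_k$. Thus $f_\infty\in\cO$.
\end{proof}

\subsection{Proof for small potentials}

It remains to find a good function with which to start. At weak coupling, we use high harmonics of $\theta$ to imitate a separable potential on large cubes.

\begin{prop}\label{start}
For $0<\epsilon\le1$ and all sufficiently large $L$, there is a continuous $L$-good function $f$ with $\|f\|\le\epsilon$.
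\end{prop}

\begin{proof}
In this proof, constants may depend on $\epsilon$ and $d$. Let $p=5L^\gamma$. For $i=1,\dots,d$, let $\omega^i_1,\dots,\omega^i_{p-1}$ be independent and uniform on $[0,\epsilon/d]$, and set $\omega^i_0=\omega^i_p=0$.

Define $U_i\in C^0(\T,\R)$ as follows. For $0\le k<p$ and $0\le\phi\le1/p$, let $U_i(k/p+\phi)$ equal $\omega_k^i$ if $\phi\le k/p^2$, equal $\omega^i_{k+1}$ if $\phi\ge(k+1)/p^2$, and be affine in between. Then every sequence $(U_i(\phi+n/p))_{n\in\Z}$ is a translate of the $p$-periodic sequence $u^i_{m,v}$ with period
$$\omega_1^i,\dots,\omega_m^i,\ v,\ \omega_{m+1}^i,\dots,\omega^i_{p-1},$$
for some $0\le m<p$ and $v\in[0,\epsilon/d]$.

Call an interval \emph{clean} if it contains no entry $v$. Among $p$ consecutive sites there is only one such entry, and disjoint clean intervals carry independent variables. We consider all the separable potentials
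\begin{equation}\label{sep}
V(n)=\sum_{i=1}^du^i_{m_i,v_i}(n_i).
\end{equation}
Put $b=\lfloor L/10\rfloor$ and $M=2d+4$. We claim that, with probability tending to one as $L\to\infty$, the following hold for all $m_i$ and $v_i$.
\begin{enumerate}[label=(\Roman*)]
\item On every clean interval of length $b$, the one-dimensional eigenvectors satisfy $\sum_j|\psi_j(z)\psi_j(y)|\le e^{-\sqrt L}$ whenever $|z-y|\ge b/3$.
\item Two disjoint clean intervals of length $b$ among $p$ consecutive sites have spectra at distance at least $L^{-a}$.
\item There are no $E$, $i$, and sites $x^1,\dots,x^M$ in one cube of radius $L^\gamma$ such that the intervals $[x^k_i-L,x^k_i+L]$ are clean and disjoint and every $H_V^{Q_L(x^k)}$ has an eigenvalue within $2L^{-a}$ of $E$.
\end{enumerate}

In each direction, a clean interval of length $b$ carries one of at most $p$ lists of variables. So (I) follows from Lemma \ref{random}(c), Markov's inequality and a union bound. By Lemma \ref{random}(a), (II) fails with probability at most $Cp^2L^{2-a}$.

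For (III), round $E$ and $v_1,\dots,v_d$ to multiples of $L^{-a}$. This replaces $2L^{-a}$ by $(d+3)L^{-a}$, and $E$ may be assumed bounded. Fix all the data, and condition on the variables in the directions other than $i$. The eigenvalues on $Q_L(x^k)$ are sums of an eigenvalue on $[x_i^k-L,x_i^k+L]$ and one of $(2L+1)^{d-1}$ fixed numbers. So the $M$ conditions are independent, and each has probability at most $CL^{d-a}$. Counting positions modulo $p$, we bound the probability that (III) fails by
$$Cp^{d}L^{a(d+1)}\big(p^dL^{d-a}\big)^M\le CL^{\gamma d+a(d+1)-Ma/2}=CL^{\gamma d-a}.$$
This proves the claim. Fix a realization satisfying (I)--(III), a potential \eqref{sep}, and an energy $E$.

Call $x$ \emph{resonant} if $H_V^{Q_L(x)}$ has an eigenvalue within $2L^{-a}$ of $E$. A cube of radius $L^\gamma$ contains at most $L^{d+1}$ resonant sites. Otherwise these sites would have more than $L^{1+1/d}$ distinct coordinates in some direction $i$. At most $2L+1$ of these coordinates give an interval that is not clean. For large $L$, the others would contain $M$ coordinates contradicting (III).

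We show next that a nonresonant site $x$ is strongly regular. Its resolvent $G$ on $Q_L(x)$ satisfies $\|G\|\le L^a/2$. Let $y$ be a boundary site, say with $y_1=x_1+L$. Separation of variables gives
$$G=\sum_\mu\Gamma_\mu\otimes P_\mu .$$
Here $P_\mu$ are the spectral projections in the other directions. The operator $\Gamma_\mu$ is the resolvent on $[x_1-L,x_1+L]$ at the energy $E-\mu$, and $\|\Gamma_\mu\|\le L^a$. By the Cauchy--Schwarz inequality, $|G(x,y)|\le\max_\mu|\Gamma_\mu(x_1,y_1)|$.

Fix $\mu$, and let $u=\Gamma_\mu(\cdot,y_1)$. There are two disjoint clean intervals of length $b$ strictly between $x_1$ and $y_1$. By (II), one of them, say $I$, has spectrum at distance at least $L^{-a}/2$ from $E-\mu$. Let $z,z+1$ be adjacent sites in the middle of $I$. Expressing $u$ on $I$ through its two boundary values and using (I), we get
$$|u(z)|,\ |u(z+1)|\le4L^{2a}e^{-\sqrt L}.$$
Truncate $u$ to the sites up to $z$. The result solves the equation except at $z$ and $z+1$. Applying $\Gamma_\mu$ gives $|u(x_1)|\le8L^{3a}e^{-\sqrt L}$. Hence $\beta\le1/8$, and $x$ is strongly regular.

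Finally, the multiples of $\alpha$ are dense in $\T^d$. So we may choose integers $j_i$ with $j_i\alpha$ as close as we like to $e_i/p$ in $\T^d$. Set
$$f(\theta)=\sum_{i=1}^dU_i(j_i\theta).$$
Then $0\le f\le\epsilon$, and
$$V_{f,\theta}(x+n)=\sum_iU_i(\phi_i+n\cdot j_i\alpha),\qquad\phi_i=j_i(\theta+x\cdot\alpha).$$
For a close enough choice of the $j_i$, this is within $\rho_L$ of $\sum_iU_i(\phi_i+n_i/p)$ for all $\theta$, all $x$ and all $|n|\le2L^\gamma$. The latter is a translate of a potential \eqref{sep}. By Lemma \ref{perturb}(a), $f$ is $L$-good.
\end{proof}

\emph{Proof of Theorem \ref{weak}:}
We may assume $\epsilon\le1$. Apply Proposition \ref{start} with $\epsilon/2$, taking $L$ so large that $22\rho_L<\epsilon/2$. Then apply Proposition \ref{all}. \qed

\subsection{Proof for arbitrary potentials}

\emph{Proof of Theorem \ref{strong}:}
We prove (b) first. Let $L$ be large, and let $\varphi$ be a step function with $\|\varphi-f\|\le\rho_L$ and $J(\varphi)\subset\cJ$. We apply Lemma \ref{sample} with $K=[-\lambda,\lambda]$ and $R=2L^\gamma$. Let $B_\theta$ be the set of $\omega$ for which, at some energy $E$, there are four disjoint cubes of radius $L$ in $Q$ whose centers are singular for $V_{\varphi,\theta}+\omega$.

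By a Neumann series, all sites are regular when $|E|>\|f\|+\lambda+1+4d$. For the remaining energies, round $E$ to a multiple of $\rho_L$. By Lemma \ref{perturb}(a), the four centers are not strongly regular for $V_{f,\theta}+\omega$ at the rounded energy.

For a fixed center and energy, this has probability at most
$$CL^{d-a}+CL^{d-1}e^{-\mu L},$$
by Lemma \ref{random}(a), the hypothesis on $f$, and Markov's inequality. The four events are independent. So $B_\theta$ has probability at most
$$C\rho_L^{-1}|Q|^4L^{4(d-a)}\le CL^{-2a+5d+4\gamma d},$$
which is less than $1/(20|Q|^3)$ for large $L$.

Lemma \ref{sample} now gives an $(L,3(4L+1)^d)$-good step function $g=\varphi+\omega$, with $J(g)\subset\cJ$ and $\|g-f\|\le\lambda+\rho_L$. Use the segment from $V^-$ to $V^+$ in \eqref{glue}. By \eqref{gluenorm} and \eqref{gluegood}, for small $\eta$ the continuous function $g^\eta$ is $L$-good and lies within $\lambda+2\rho_L$ of $f$. Proposition \ref{all} gives $\dist(f,\cO)\le\lambda+24\rho_L$. Letting $L\to\infty$ proves (b).

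Part (a) follows from (b) and Lemma \ref{random}(b). Under the hypothesis of (c), $\cO$ is dense by (b). By \eqref{stable}, the set of $f$ having a gap with a given label is open, so $\cO$ is a $G_\delta$ set. \qed

\end{document}
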